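\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Area}{\mathrm{Area}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}

\title{Uniformized random triangulations of high genus\\ have asymptotically minimal diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glue $2n$ equilateral triangles into a uniform random triangulation of genus $g\sim\theta n$, with $0<\theta<1/2$, and endow the resulting Riemann surface with its hyperbolic metric. We prove that its diameter is $\log g+O(\log\log g)$. For every $\theta$ this is asymptotically the smallest possible diameter in genus $g$, and it is half of the value obtained when the genus is not prescribed. We also prove that these surfaces have a uniform spectral gap, that their typical distances are $\log g+O(1)$, and that Brownian motion on them has cutoff at the earliest possible time. The main tools are a peeling process driven by the Poincar\'e metric of the explored region and a surgery that raises the genus.
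\end{abstract}

\section*{Introduction}

Curien \cite{Cur16} constructed the planar stochastic hyperbolic triangulations and conjectured, with Benjamini, that they are the local limits of uniform triangulations of linear genus. Budzinski and Louf \cite{BL21} proved this for triangulations with loops allowed. The graph metric of these maps has since been studied at large scales \cite{BCL23,Lio26,LL26,Lou25}, with random hyperbolic surfaces as a guiding analogy.

A triangulation of genus at least two also \emph{is} a hyperbolic surface, by uniformization. The conformal structure appears among the perspectives of \cite{Cur16}, and Brooks and Makover \cite{BM04} initiated the study of the hyperbolic geometry of random triangulated surfaces (see also \cite{Vas21}). As far as we know, this geometry has been described only when the genus is left free. In that case there are very few vertices, and away from them the metric is close to that of a gluing of ideal triangles. Here we treat the regime of the Benjamini--Curien conjecture, where vertices have positive density and no such explicit approximation is available.

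\paragraph{The diameter.} A triangulation is a closed connected oriented surface obtained by gluing triangles along their sides. Loops and multiple edges are allowed, and one side of one triangle is distinguished as the root. Throughout the paper we fix $\theta\in(0,1/2)$ and a sequence $g=g_n$ with $g/n\to\theta$, and we let $T$ be uniform among triangulations of genus $g$ with $2n$ triangles.

Making every triangle equilateral with unit sides gives the \emph{flat metric}, and hence a Riemann surface $X$. Unless stated otherwise, distances $d$, lengths and areas refer to the conformal metric of curvature $-1$ on $X$. The total area is
$$\vv=4\pi(g-1).$$
We write \emph{whp} for ``with probability tending to $1$ as $n\to\infty$''. The positive constants $c,C$ depend only on $\theta$ and may change from line to line.

\begin{theorem}[Minimal diameter]\label{thm:diam}
For every $\theta\in(0,1/2)$, whp
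$$\log g\ \le\ \diam(X)\ \le\ \log g+10\log\log g .$$
\end{theorem}

The lower bound holds for every hyperbolic surface, since a ball of radius $r$ has area at most $2\pi(\cosh r-1)$. Budzinski, Curien and Petri \cite{BCP21b} showed that it is asymptotically attained, using random gluings of pants designed for this purpose (see also \cite{CL26}). Mathien and Petri \cite{MP26} sharpened their bound to $\log g+25\log\log g+O(1)$. Theorem \ref{thm:diam} says that almost every triangulation of linear genus does at least as well.

This contrasts with the two closest models. When the genus is not prescribed, the hyperbolic diameter is asymptotic to $2\log g$ \cite{BCP21a}. In the graph metric of $T$, distances are logarithmic \cite{BCL23,Lio26} with constants depending on $\theta$, and the Cheeger constant is of order $1/\log n$ \cite{BCL23}. Uniformization removes the dependence on $\theta$ from the leading term. It also removes the bottlenecks, as we now explain.

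\paragraph{Isoperimetry, volume growth and Brownian motion.} In the hyperbolic plane the area of a domain is at most its perimeter, and the constant $1$ is optimal. Small subsets of $X$ obey nearly the same inequality.

\begin{theorem}[Sharp isoperimetry]\label{thm:iso}
Whp, every compact subsurface $\Omega\subset X$ with piecewise smooth boundary and area $a\le\vv/2$ satisfies
$$a\le\Big(1+\frac{C}{\log^2(\vv/a)}\Big)\,\len(\partial\Omega).$$
In particular the Cheeger constant of $X$ and the first positive eigenvalue $\lambda_1(X)$ of its Laplacian are at least $c$.
\end{theorem}

The error term is summable over the scales $a=2^{-i}\vv$. Balls therefore grow as in the hyperbolic plane, up to a constant factor, until they cover half of the surface. Write $\inj(x)$ for the injectivity radius at $x$ and $p_t$ for the kernel of $e^{t\Delta}$.

\begin{theorem}[Typical distances and cutoff]\label{thm:typ}
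Fix $R,\eps>0$. The following hold whp.
\begin{enumerate}
\item[(i)] The set $\{x:\inj(x)<R\}$ has area at most $\eps\vv$.
\item[(ii)] Let $\inj(x)\ge1$. For $r\ge1$ the ball of radius $r$ around $x$ has area at least $\min(\vv/2,ce^r)$, and for $t\ge 0$
$$\Area\{y:|d(x,y)-\log g|\ge t\}\le Ce^{-t}\vv .$$
\item[(iii)] For every $x\in X$, the total variation distance between $p_t(x,\cdot)$ and the uniform law is at least $1-\eps$ at time $(1-\eps)\log g$ and at most $\eps$ at time $(1+\eps)\log g$.
\end{enumerate}
\end{theorem}

Point (i) is Benjamini--Schramm convergence to the hyperbolic plane. Golubev and Kamber \cite{GK19} obtained cutoff on hyperbolic surfaces from spectral hypotheses such as $\lambda_1\ge1/4$. Here Theorem \ref{thm:iso} replaces these hypotheses.

\paragraph{Conformal peeling.} To prove Theorem \ref{thm:iso} we cut $T$ and count, following the method of \cite{BCL23,Lou25}. We transfer the outcome to closed geodesics by a length--area argument. As in Mirzakhani's work on Weil--Petersson surfaces \cite{Mir13}, general domains then reduce to geodesic ones.

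Theorem \ref{thm:iso} alone gives only $2\log g$ for the diameter. To do better we show that two explorations must collide, a strategy that goes back to \cite{BF82} and is used in \cite{BCP21a,BCP21b}. We meet two obstacles.

First, the hyperbolic metric at a point depends on all of $T$, so its balls cannot be revealed step by step. We use instead a peeling process \cite{Ang03,Cur16} guided by the Poincar\'e metric of the region already explored. This metric is known to the explorer, and it dominates the true one.

Second, we have no estimates for the peeling probabilities once the boundary has linear length. We use a switching argument instead. Two explorations that avoid each other can be spliced together at $j$ vertices in very many ways. This raises the genus by about $j/2$, and there are too few triangulations of that genus to accommodate the results. (Vertex gluings that raise the genus are central in Chapuy's work on unicellular maps \cite{Cha11}.)

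\paragraph{A conjecture.} We expect that $\lambda_1(X)\to1/4$ in probability, but we do not prove this. See Section \ref{sec:comments}.

\tableofcontents

\section{Counting estimates}

We always assume $n$ large, and we set
$$\Lambda=\log\log n.$$

\subsection{Enumeration}
Let $\tau(N,h)$ be the number of triangulations of genus $h$ with $2N$ triangles. We use three known results.
\begin{enumerate}
\item[(E1)] \cite{BL21} If $h/N\to x\in[0,1/2)$, then $\tau(N-1,h)/\tau(N,h)\to\lambda(x)$, where $\lambda$ is positive, continuous and strictly decreasing.
\item[(E2)] \cite{BL21} Uniformly in $0\le h\le(N+1)/2$,
$$\tau(N,h)=N^{2h}\exp\big(Nf(\min(\tfrac hN,\tfrac12))+o(N)\big),$$
where $f$ is continuous on $[0,1/2]$ and $f(0)=-\log\lambda(0)$. Moreover $f$ is concave \cite{BCL23}.
\item[(E3)] \cite{Lou25} If $h/N\to x\in(0,1/2)$, then $N^2\tau(N,h-1)/\tau(N,h)$ has a finite limit. This limit is a positive multiple of $1-12\lambda(x)-24\lambda(x)^2H(\lambda(x))$, where $H$ is a power series with positive coefficients.
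\end{enumerate}
The last expression is nonnegative for every $x$ and strictly increasing in $x$, so the limit in (E3) is positive.

By compactness there are $\eps_0>0$ and $\kappa_1<\lambda(0)$ such that, whenever $|N-n|$ and $|h-g|$ are at most $10\eps_0n$,
\begin{equation}\label{eq:ratio}
c\le\frac{\tau(N-1,h)}{\tau(N,h)}\le\kappa_1,\qquad \frac c{n^2}\le\frac{\tau(N,h-1)}{\tau(N,h)}\le\frac C{n^2}.
\end{equation}
Fix $\kappa_2\in(\kappa_1,\lambda(0))$. For every $\eta>0$ we have $f(x)\le f(0)+\eta+C_\eta x$, so (E2) gives
\begin{equation}\label{eq:crude}
\tau(N,h)\le C\kappa_2^{-N}(CN)^{2h}\qquad\text{for all }N\ge1,\ h\ge0 .
\end{equation}

\subsection{Small sets}
We identify a set $K$ of triangles with its closed union in $X$. We write $|K|$ for the number of its triangles and $\partial K$ for the set of edges with a triangle of $K$ on exactly one side. \emph{Connected} refers to the closed union, and \emph{edge-connected} to the dual graph.

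Gluing the triangles outside $K$ along the edges outside $K$ gives a surface with boundary $S(K)$, whose interior is $X\setminus K$. Its boundary cycles are the \emph{holes} of $K$, and their vertices are the \emph{corners}. Several corners may lie at the same vertex of $T$.

To \emph{cap} the holes, cut along them and close each hole of length $p$, on both sides, with a wheel of $p$ triangles. Every component of $K$ and of $S(K)$ becomes a closed triangulation. For a component of $K$, its genus is that of a regular neighbourhood. We can recover $T$ from one pair of corresponding oriented spokes for each hole.

A \emph{piece} is a set $K$ of triangles such that $K$ and $X\setminus K$ are nonempty and connected, and $|K|\le\eps_0n$. We write $m=|K|$, $\ell=|\partial K|$ and $k=-\chi(K)$. Note that $\ell\le3m$ and $-1\le k\le2m$.

\begin{lemma}\label{lem:piece}
If $\eps_0$ is small enough, then whp every piece satisfies:
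\begin{enumerate}
\item[(a)] $m\le C(\ell+\log n)$;
\item[(b)] $m\le C(\ell+\Lambda)$ if $k\ge0$;
\item[(c)] $m+k\log(n/k)\le C\ell$ if $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K$ has genus $h$ and $b$ holes, then $k=2h+b-2$ and $S(K)$ has genus $g-h-b+1$. At the cost of a factor $2$ we count only pairs $(T,K)$ whose root lies outside $K$. By capping, their number is at most
$$\tau\Big(\frac{m+\ell}2,h\Big)(Cm)^b\cdot\tau\Big(n-\frac{m-\ell}2,\,g-h-b+1\Big)(Cn)^b .$$
Bound the first factor by \eqref{eq:crude}. By \eqref{eq:ratio}, the third is at most $\kappa_1^{m/2}C^\ell(C/n^2)^{h+b-1}\tau(n,g)$. The total exponent of $n$ is $b-2(h+b-1)=-k$. Since $\kappa_1<\kappa_2$, powers of $m$ can be absorbed, and the expected number of pieces with given $(m,\ell,k)$ is at most
$$C_1^\ell\,e^{-2c_1m}\,(C_1m/n)^k$$
for some $c_1>0$ and $C_1\ge2$. Decrease $\eps_0$ so that $C_1\eps_0\le1/4$.

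Sum this bound over $k\ge-1$ and over the $\ell$ with $C_1^\ell\le e^{c_1m}$. The result is at most $Cne^{-c_1m}$, and summing over $m\ge C\log n$ proves (a). If $k\ge0$ the factor $n$ disappears, and summing over $m\ge\Lambda$ proves (b).

Finally, sum over all $m$, all $k\ge1$, and the $\ell$ with $C_1^\ell\le e^{c_1m}(n/C_1m)^{k/2}$. The result is $O(n^{-1/2})$. Hence whp $m+k\log(n/C_1m)\le C\ell$ for all pieces with $k\ge1$. As $k\log(C_1m/k)\le C_1m$, this proves (c).
\end{proof}

\subsection{Large sets and large degrees}
Cuts with two connected sides are treated in \cite{BCL23}. We need to allow any number of components.

\begin{lemma}\label{lem:large}
For every $\eps>0$ there is $\delta>0$ such that whp every set $F$ of triangles with $\eps n\le|F|\le2n-\eps n$ has $|\partial F|\ge\delta n$.
\end{lemma}

\begin{proof}
Write $o_\delta(n)$ for a quantity whose ratio to $n$ tends to $0$ when $n\to\infty$ and then $\delta\to0$. Suppose that $\ell=|\partial F|<\delta n$, and cap the $b\le\ell$ holes of $F$. We obtain $J\le b+1$ closed triangulations, with $2N_i$ triangles and genus $h_i$, where
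$$\sum N_i=n+\ell,\qquad\sum h_i=g-(b-J+1),\qquad N_i\le(1-\eps/3)n$$
if $\delta$ is small. There are $e^{o_\delta(n)}$ choices for all these parameters.

The triangulations can be listed in $J!$ orders, and the $b$ pairs of spokes form an unordered set. So the number of pairs $(T,F)$ is at most the sum over the parameters of
$$\frac{(Cn)^{2b+1}}{b!\,J!}\prod_i\tau(N_i,h_i)\ \le\ e^{o_\delta(n)}\,n^{2g}\prod_i\frac{\tau(N_i,h_i)}{n^{2h_i}}.$$
Here we used $n^{2J-2}/(b!\,J!)\le(n^{J-1}/(J-1)!)^2\le e^{o_\delta(n)}$.

Now apply (E2). Each error term is at most $\eta N_i+C_\eta$, with $\eta$ arbitrary, so together they contribute $o_\delta(n)$. By the concavity and continuity of $f$, the logarithm of the last product is at most
$$nf(\theta)+\sum_i2h_i\log(N_i/n)+o_\delta(n)\ \le\ nf(\theta)-\tfrac23\eps\theta n+o_\delta(n).$$
Divide by $\tau(n,g)=n^{2g}e^{nf(\theta)+o(n)}$ and take $\delta$ small.
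\end{proof}

\begin{remark}
Let $F$ be a largest set with $|F|\le2n-\eps n$ and $|\partial F|\le\delta|F|/4$. By the lemma $|F|<\eps n$, and by maximality the dual graph with $F$ removed is an expander. Together with \cite[Theorem 3]{LL26}, this shows that the main theorem of \cite{LL26} holds whp, as conjectured there.
\end{remark}

\begin{lemma}\label{lem:deg}
Whp all vertices of $T$ have degree at most $C\log n$.
\end{lemma}

\begin{proof}
Let $j=\lceil\log n\rceil$ and consider a face of degree $D\ge2j$ in the dual cubic map. Choose $2j$ of its sides and join them in consecutive pairs by $j$ disjoint chords. This produces a cubic map of genus $g$ with $2(n+j)$ vertices, in which all the chords border one face of degree at most $D+j$. The operation is undone by specifying this face, the chords and the old root. By \eqref{eq:ratio}, the probability that some vertex has degree $D$ is therefore at most
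$$Cn^2\,C^j\binom{D+j}{j}\Big/\binom D{2j}\le Cn^2(Cj/D)^j .$$
Sum over $C'j\le D\le6n$ with $C'$ large.
\end{proof}

\section{Geometric properties}

\subsection{From the flat metric to the hyperbolic metric}
For a connected open set $U\subset X$, let $\rho_U$ be the density, relative to the flat metric, of the Poincar\'e metric of $U$ (its complete conformal metric of curvature $-1$). By the Schwarz lemma, holomorphic maps do not increase Poincar\'e metrics. In particular $\rho_X\le\rho_U$.

Let $\nu(z)\le1/\sqrt3$ be the flat distance from $z$ to the nearest vertex, and set
$$\sigma=\frac1{\nu\log(1/\nu)},\qquad\mu=\sigma^2\cdot(\text{flat area}).$$
All triangles have the same finite $\mu$-measure.

\begin{lemma}\label{lem:schwarz}
(i) If $U$ contains all points at flat distance less than $1/10$ from $z$, then $\rho_U(z)\le C\sigma(z)$. In particular $\Area\le C\mu$.

(ii) On the event of Lemma \ref{lem:deg}, a point at flat distance at most $1/3$ from a vertex is within distance $\Lambda+C$ of that vertex. Moreover every point of a triangle is within distance $\Lambda+C$ of its centre.
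\end{lemma}

\begin{proof}
If $\nu(z)\ge1/40$, a Euclidean disc of radius $1/40$ immerses isometrically into $U$ around $z$, so $\rho_U(z)\le80$. Otherwise $U$ contains the punctured flat disc of radius $1/20$ around the nearest vertex. Its Poincar\'e density is $1/(\nu\log(1/(20\nu)))$, whatever the cone angle. This proves (i).

The flat disc of radius $1/2$ around a vertex of degree $D$ is uniformized by $\zeta\mapsto(2\zeta)^{6/D}$. A radial segment of flat length $1/3$ issued from the vertex thus has length at most $\log\frac{1+s}{1-s}\le\log(CD)$, where $s=(2/3)^{6/D}$. Combined with (i), this proves (ii).
\end{proof}

For a Lipschitz function $u$ on $X$, the energy $\mathcal E(u)=\int|\nabla u|^2$ is the same in all conformal metrics. Let $\bar u(t)$ be the flat average of $u$ on the triangle $t$, and let $|\nabla_e\bar u|$ be the absolute difference of the averages on the two sides of an edge $e$. Then
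\begin{equation}\label{eq:poincare}
\sum_e|\nabla_e\bar u|^2\le C\mathcal E(u),\qquad\sum_t\int_t|u-\bar u(t)|^2\,d\mu\le C\mathcal E(u).
\end{equation}
Both bounds are sums of standard inequalities on one equilateral triangle. The first uses the Poincar\'e and trace inequalities. The second uses the Poincar\'e inequality and the two-dimensional Hardy inequality $\int w^2\sigma^2\le C\|w\|_{H^1}^2$.

\begin{lemma}\label{lem:energy}
For every $\eps>0$ there is $\eta>0$ such that whp the following holds. Let $u:X\to[0,1]$ be Lipschitz, with $\mathcal E(u)\le\eta n$ and $\mu(u=0)\ge\eps n$. Then $\mu(u=1)<\eps n$, and there is an edge-connected set $G$ of at least $2n-\eps n$ triangles on which $\bar u\le1/4$.
\end{lemma}

\begin{proof}
Let $\eps'$ be a small multiple of $\eps$. By \eqref{eq:poincare} and Cauchy--Schwarz,
$$\int_0^1|\partial\{\bar u\le s\}|\,ds=\sum_e|\nabla_e\bar u|\le C\sqrt\eta\,n.$$
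So for some $s\in[1/8,1/4]$ the set $F=\{\bar u\le s\}$ has $|\partial F|\le C\sqrt\eta\,n$. Also by \eqref{eq:poincare}, $\mu(\{u=0\}\setminus F)\le C\eta n$, whence $|F|\ge2\eps'n$ for small $\eta$.

Any union of edge-connected components of $F$ has its boundary in $\partial F$. For small $\eta$, Lemma \ref{lem:large} forbids its size to lie in $[\eps'n,2n-\eps'n]$. Adding the components one at a time, we see that one of them, $G$, has more than $2n-\eps'n$ triangles. Finally \eqref{eq:poincare} gives $\mu(u=1)\le C\eps'n+C\eta n<\eps n$.
\end{proof}

\subsection{Lengths of geodesics}

\begin{proposition}\label{prop:geo}
The following hold whp.
\begin{enumerate}
\item[(i)] Every closed geodesic of $X$ has length at least $c/\Lambda$.
\item[(ii)] Let $Y\subset X$ be a compact connected subsurface with no contractible boundary curve, and suppose that $k=-\chi(Y)$ satisfies $1\le k\le\frac34(2g-2)$. Then the sum $L$ of the lengths of the geodesics homotopic to its boundary curves is at least $ck\log(n/k)$.
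\end{enumerate}
\end{proposition}

\begin{proof}
We treat both cases together. In case (i), let $Z$ be a shortest closed geodesic, $L$ its length and $Y$ a thin annulus around it, and put $k=0$, $w=\Lambda$. In case (ii), isotope $Y$ into the corresponding subsurface with geodesic boundary, let $Z$ be the closure of the latter, and put $w=0$. In both cases $\Area(Z)=2\pi k$. We may assume that $L/n$ is below any prescribed constant, since otherwise there is nothing to prove.

\emph{Enclosing $Z$ in pieces.} The \emph{thick part} of a triangle is the set where $\nu\ge1/10$. It carries more than $9/10$ of the flat area, and its diameter is at most a constant $R_0$ by Lemma \ref{lem:schwarz}. Let
$$u=\min\big(1,(R_0+1-d(\cdot,Z))_+\big).$$
The set $\{u>0\}\setminus Z$ has area at most $CL$. Hence $\mathcal E(u)\le CL$ and $\mu(u=0)\ge cn$. Lemma \ref{lem:energy} provides an edge-connected set $G$ of at least $2n-\eps_0n$ triangles on which $\bar u\le1/4$.

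Let $F$ be the set of triangles whose thick part meets $Z$, so that $\bar u>9/10$ on $F$. The set $Z$ is connected and is not contained in a disc. So if it enters the flat disc of radius $1/10$ around a vertex, it meets the boundary of this disc, and the vertex belongs to $F$. Consequently $Z$ is covered by $F$ and the discs around the vertices of $F$, and $F$ is connected.

For $s\in[1/4,3/4]$, take the connected component of $\{\bar u>s\}$ containing $F$. Add to it all the components of its complement except the one containing the triangles of $G$, and call the result $K_s$. The sets $K_s$ are pieces, and they decrease with $s$. Every edge of $\partial K_s$ separates $\{\bar u>s\}$ from $\{\bar u\le s\}$. Denote their parameters by $m(s),\ell(s),k(s)$.

Some regular neighbourhood of $K_s$ contains $Y$ in its interior. The complement of $Y$ in this neighbourhood has no disc component, because no curve of $\partial Y$ is contractible. Therefore $k(s)\ge k$.

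\emph{Length and area.} For $s<s'$, Cauchy--Schwarz over the at most $3m(s)$ edges of $K_s$, together with \eqref{eq:poincare}, gives
\begin{equation}\label{eq:la}
\int_s^{s'}\ell(t)\,dt\le C\sqrt{L\,m(s)}.
\end{equation}
By Lemma \ref{lem:piece} we have $m(t)\le C(\ell(t)+w)$, so
$$(s'-s)\,m(s')\le C\sqrt{L\,m(s)}+Cw .$$
Put $Q=\sup_s(s-\frac14)^2m(s)$. Taking for $s$ the midpoint of $[1/4,s']$ yields $Q\le C\sqrt{LQ}+Cw$. Hence $m(1/2)\le16Q\le C(L+w)$. By \eqref{eq:la}, some $s\in[1/2,3/4]$ then satisfies
$$\ell(s)\le C\sqrt{L(L+w)} .$$
In case (i) we conclude from $\ell(s)\ge1$. In case (ii) we have $k\le k(s)\le2\eps_0n\le n/e$, and Lemma \ref{lem:piece}(c) gives $k\log(n/k)\le k(s)\log(n/k(s))\le CL$.
\end{proof}

Monk and Thomas \cite{MT22} call a surface \emph{$L$-tangle-free} if all its embedded geodesic pairs of pants and one-holed tori have total boundary length larger than $2L$. They prove two facts about such a surface. Every ball of radius $L/8$ is isometric to a ball in the hyperbolic plane or in a hyperbolic cylinder. The closed geodesics shorter than $L/4$ lie in pairwise disjoint embedded cylinders of width at least $L/4$. The case $k=1$ above shows that
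\begin{equation}\label{eq:tangle}
X\text{ is whp }(c\log n)\text{-tangle-free.}
\end{equation}

\subsection{Isoperimetry}
We shall need Theorem \ref{thm:iso} for the Poincar\'e metrics of explored regions too. Let $U$ be either $X$ or the interior of an edge-connected set of triangles; its Poincar\'e metric has no cusps. We say that $U$ is \emph{full away from} a point $y$ if it contains every closed disc of $X\setminus\{y\}$ whose boundary lies in $U$.

\begin{proposition}\label{prop:iso}
Work on the event of Proposition \ref{prop:geo}, and let $U$ be full away from $y$. Let $\Omega\subset U$ be a compact connected subsurface with piecewise smooth boundary. Suppose that it has area $a\le\vv/2$ and perimeter $L$ in the Poincar\'e metric of $U$. Then
$$a\le\Big(1+\frac C{\log^2(\vv/a)}\Big)L+2\pi\iota,$$
where $\iota=1$ if some curve of $\partial\Omega$ bounds a disc of $X$ not contained in $U$, and $\iota=0$ otherwise.
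\end{proposition}

\begin{proof}
Lengths and areas are measured in $U$. A disc in $U$ has area at most its perimeter. We may thus assume that no curve of $\partial\Omega$ bounds a disc of $U$ containing $\Omega$. Let $\Omega'$ be the union of $\Omega$ and the discs of $U$ bounded by curves of $\partial\Omega$, and let $k'=-\chi(\Omega')\ge0$.

Consider a curve $\gamma$ of $\partial\Omega'$ and the geodesic $\gamma^*$ of $U$ homotopic to it. Let $s(\gamma)$ be the signed area swept by a homotopy from $\gamma^*$ to $\gamma$, counted positively outwards. Lift $\gamma$ to the annular cover, with metric $dr^2+\cosh^2r\,dt^2$. There $s(\gamma)=\pm\int_\gamma\sinh r\,dt$ by Stokes' formula, and $\len(\gamma^*)=|\int_\gamma dt|$. For $\eta\ge0$ we have $|\sinh r|+\eta\le\sqrt{1+\eta^2}\cosh r$, so
\begin{equation}\label{eq:stokes}
|s(\gamma)|+\eta\,\len(\gamma^*)\le\sqrt{1+\eta^2}\ \len(\gamma).
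\end{equation}
For the other curves of $\partial\Omega$, let $-s(\gamma)$ be the area of the enclosed disc and put $\len(\gamma^*)=0$. Then \eqref{eq:stokes} still holds. The Gauss--Bonnet formula gives
\begin{equation}\label{eq:gb}
a=2\pi k'+\sum_{\gamma\subset\partial\Omega}s(\gamma),\qquad\text{and so}\qquad|a-2\pi k'|\le L .
\end{equation}
The proposition is trivial if $L\ge a$, and also if $a\ge\vv/4$ and $L\ge a/2$. In the remaining cases \eqref{eq:gb} gives $2\pi k'\le\min(2a,\frac34\vv)$. By \eqref{eq:gb} we may also assume that $k'>\iota$.

Suppose that a curve of $\partial\Omega'$ bounds a disc of $X$. Then $\iota=1$ and the disc contains $y$. Such discs lying outside $\Omega'$ are disjoint, so there is at most one of them. If such a disc contained $\Omega'$, all the other curves of $\partial\Omega'$ would bound discs outside $\Omega'$, and we would get $k'\le0$, which is excluded.

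Adding at most $\iota$ discs to $\Omega'$ therefore gives a subsurface $Y$ as in Proposition \ref{prop:geo}(ii), with $k'-\iota\le k\le k'$. Geodesics of $U$ are at least as long as the corresponding geodesics of $X$. Moreover $n/k\ge\vv/(2\pi k')\ge\max(\frac43,\frac{\vv}{2a})$, so that $\log(n/k)\ge c\log(\vv/a)$. Hence
$$2\pi k\le\eta\sum_\gamma\len(\gamma^*)\qquad\text{with}\qquad\eta=\frac C{\log(\vv/a)} .$$
By \eqref{eq:stokes} and \eqref{eq:gb} we get $a-2\pi\iota\le\sqrt{1+\eta^2}\,L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Apply the proposition with $U=X$ to each component of $\Omega$ and sum, noting that the factor in front of $L$ increases with $a$. The bound on $\lambda_1$ follows from Cheeger's inequality.
\end{proof}

\subsection{Volume growth and Brownian motion}

\begin{proposition}\label{prop:growth}
Work on the event of Proposition \ref{prop:geo}. Let $x\in U$, where either $U=X$, or $U$ is full away from a point $y$ with $d(x,y)\ge\log g$. Let $V(r)$ be the area of the ball of radius $r$ around $x$ in the Poincar\'e metric of $U$. Then for $r\ge1$,
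$$V(r)\ge\min\big(\vv/2,\ c\,i(x)^2e^r\big),\qquad\text{where }\ i(x)=\min(1,\inj(x))\ge c/\Lambda .$$
\end{proposition}

\begin{proof}
Suppose first that $U\ne X$. Take a simple closed curve of length at most $2\pi\sinh r$ in the closed ball of radius $r$, and assume that it bounds a disc of $X$ containing $y$. In the metric of $X$, this disc has area at most $2\pi\sinh r$ and lifts to the hyperbolic plane. So $y$ is within distance $r+1$ of the curve, and $d(x,y)\le2r+1$. No such curve can therefore exist for $r\le\frac13\log g$.

This has two consequences, which are obvious when $U=X$. First, $\iota=0$ for the balls of radius $r\le\frac13\log g$. Second, $V(1)\ge\pi i(x)^2$. Indeed, a shortest geodesic loop of $U$ at $x$ is simple, and if it were shorter than $2i(x)$ it would bound a disc of $X$ containing $y$.

Outside a discrete set of radii, the closed ball is a subsurface with piecewise smooth boundary of length $V'(r)$. As long as $V\le\vv/2$, Proposition \ref{prop:iso} gives
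$$1\le\Big(1+\frac C{\log^2(\vv/V)}\Big)\frac{V'}{V-2\pi\iota}.$$
Since $\int_0^{\vv/2}\frac{dV}{V\log^2(\vv/V)}=\frac1{\log2}$, integration yields $V(r)\ge cV(1)e^r$ in the range where $\iota=0$. For $r\ge\frac13\log g$ we then have $V\ge g^{1/4}$, and the term $2\pi\iota$ changes the integral by only $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typ}]
(i) By \eqref{eq:tangle} and Proposition \ref{prop:geo}(i), the primitive closed geodesics shorter than $2R$ have disjoint collars of area at least $n^c$. So there are $o(n)$ of them. Each contributes to $\{\inj<R\}$ an area bounded in terms of $R$.

(ii) The growth bound is Proposition \ref{prop:growth} with $U=X$. It shows that $V(r_0)=\vv/2$ for some $r_0\le\log g+C$. For $r\ge r_0$, apply Theorem \ref{thm:iso} to the complement of the ball and integrate as above. This gives $\vv-V(r_0+t)\le Ce^{-t}\vv$. The other tail follows from $V(r)\le\pi e^r$.

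(iii) The diffusion generated by $\Delta$ has speed $1$ in the hyperbolic plane. At time $(1-\eps)\log g$ it is thus, with probability $1-o(1)$, in a ball of area $o(g)$. This proves the lower bound.

For the upper bound we use an $L^p$ form of the classical Faber--Krahn argument \cite{Gri94}. Fix $p>1$ with $p^2<1+\eps/2$. By Theorem \ref{thm:iso} and Cheeger's inequality, there is $\eta>0$ such that $\mathcal E(\phi)\ge\frac1{4p}\int\phi^2$ whenever $\{\phi\neq0\}$ has area at most $\eta\vv$. Put $h=1/(\eta\vv)$ and $w_t=(p_t(x,\cdot)-h)_+$. The set $\{w_t>0\}$ has area at most $\eta\vv$, so
$$\frac d{dt}\int w_t^p=-\frac{4(p-1)}p\,\mathcal E(w_t^{p/2})\le-\frac{p-1}{p^2}\int w_t^p .$$
The Li--Yau bound $p_1\le C/\inf_z\Area(B(z,1))$ \cite{LY86} gives $p_1\le C\Lambda^2$. By H\"older's inequality,
$$\|w_t\|_1^p\le\big(C\Lambda^2\,\vv\,e^{-(t-1)/p^2}\big)^{p-1},$$
which tends to $0$ at $t=(1+\eps/2)\log g$. The remaining part $\min(p_t(x,\cdot),h)$ has squared $L^2$ norm at most $h$. After a further time $s=\frac\eps2\log g$, its $L^1$ distance to its mean is at most $\eta^{-1/2}e^{-\lambda_1s}$, which also tends to $0$.
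\end{proof}

\section{The diameter}

\subsection{The conformal peeling}
Fix two triangles, each with a marked side, and let $x$ and $y$ be their centres. To \emph{fill} a set of triangles is to add to it all the components of its complement that are open discs not containing $y$.

The \emph{exploration from $x$ aimed at $y$} is an increasing sequence of edge-connected sets of triangles, called its \emph{stages}. The first stage is obtained by filling the triangle of $x$. Given a stage $K\ne X$ with interior $U$, let $d_U$ be the Poincar\'e distance of $U$ and put
$$R(K)=\min\{d_U(x,z):z\in U\text{ is at flat distance at most }1/10\text{ from }\partial K\}.$$
Take a minimizer $z$, and an edge $e\in\partial K$ closest to $z$ in the flat metric of $K$. Ties are broken by a fixed rule depending only on $K$, rooted at the marked side of the triangle of $x$. The next stage is obtained by adding the triangle on the other side of $e$ and filling.

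The choice of $e$ depends only on the rooted map $K$, and not on the rest of $T$. The first triangle and the triangles added across the chosen edges are called \emph{peeled}. Their union $P$ is connected, and $K$ consists of $P$ and of some disc components of $X\setminus P$ not containing $y$.

We record three facts. First, on the event of Lemma \ref{lem:deg},
\begin{equation}\label{eq:reach}
\text{the triangle peeled from }K\text{ lies within distance }R(K)+3\Lambda+C\text{ of }x.
\end{equation}
Indeed, $d(x,z)\le R(K)$. If $z$ is within flat distance $1/3$ of an endpoint of $e$, go from $z$ to this endpoint, then to the centre of the new triangle, then to any of its points, using Lemma \ref{lem:schwarz}(ii) each time. Otherwise $z$ is within distance $C$ of this centre by Lemma \ref{lem:schwarz}(i).

Second, Lemma \ref{lem:schwarz}(i) shows that
\begin{equation}\label{eq:inside}
\rho_U\le C\sigma\text{ on the $d_U$-ball of radius $R(K)$ around $x$, so that }\ V(R(K))\le C|K| .
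\end{equation}

Third, $U$ is full away from $y$. This follows from the next observation, applied with $W=K$.
\begin{itemize}
\item[$(*)$] Let $W$ be a connected set of triangles and $D$ an open disc with $W\not\subset D$. Then every component of $X\setminus W$ contained in $D$ is a disc.
\end{itemize}
To see this, take a Jordan curve in such a component. It bounds a disc inside $D$. This disc cannot meet $W$, because $W$ is connected, avoids the curve and is not contained in $D$.

\subsection{A long hole}
The next count resembles the one used in \cite{GPY11} to rule out short pants decompositions.

\begin{lemma}\label{lem:hole}
There is $\delta_0>0$ such that whp, for all $x$ and $y$, some stage of the exploration from $x$ aimed at $y$ has a hole of length at least $\delta_0n$.
\end{lemma}

\begin{proof}
We encode the triangulations for which this fails for some $x,y$. Refine the exploration by revealing each filled disc one triangle at a time, according to a fixed rule. As usual, two boundary sides glued to each other are regarded as bounding a disc without triangles. At each of the fewer than $2n$ steps, the third vertex of the new triangle is one of the following:
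\begin{enumerate}
\item[(a)] an inner vertex of the unexplored surface;
\item[(b)] a corner of the same hole, and the unexplored component splits in two;
\item[(c)] a corner of the same hole, and the unexplored component stays connected;
\item[(d)] a corner of another hole.
\end{enumerate}
Record the identifications on the first triangle, the type of each step, which new holes bound no triangle or are to be filled, and the position of the root of $T$. This gives $C^n$ possibilities. Given also the positions of the corners, we can replay the exploration and recover $T$.

A step of type (d) raises the genus of the explored part, and a step of type (c) lowers the total genus of the unexplored part. So each type occurs at most $g$ times. There are at most $Cn$ positions in case (d). Case (c) cannot occur in a disc, so it involves a hole of a stage and offers at most $2\delta_0n$ positions.

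In case (b), we record the side with fewer triangles and the length of the new hole on that side. If this side has $m$ triangles, the length is at most $3m+2$. For each $i\ge0$, at most $2n/2^i$ steps leave at least $2^i$ triangles on both sides. Indeed, these steps are the branch points of a forest whose leaves are disjoint sets of at least $2^i$ triangles. The product of the recorded lengths is therefore at most $C^n$. Since $\sum_{w\ge1}w^{-2}<\infty$, only exponentially many sequences of at most $2n$ positive integers have such a product.

In total there are at most $C^n(2\delta_0n)^g(Cn)^g$ codes. By (E2) this is $o(\tau(n,g))$ if $\delta_0$ is small.
\end{proof}

\subsection{Two explorations}
Let $M$ be a large constant, fixed in Proposition \ref{prop:splice}, and let $q=\lceil M\log n\rceil$. When they exist, define:
\begin{itemize}
\item $A$, the first stage of the exploration from $x$ aimed at $y$ with a hole $\alpha$ of length at least $\delta_0n$;
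\item $B$, the first stage of the exploration from $y$ aimed at $x$ with a hole $\beta$ of length at least $q$.
\end{itemize}
If several holes qualify, choose one by a fixed rule. One step merges at most two holes and adds at most one to the total length, so $\beta$ has length at most $2q$.

\begin{lemma}\label{lem:two}
Whp the following hold for all centres $x,y$ with $d(x,y)\ge\log g$.
\begin{enumerate}
\item[(i)] $A$ exists, and its peeled triangles lie within distance $\log g+3\Lambda+O(\log\Lambda)$ of $x$.
\item[(ii)] $B$ exists, and its peeled triangles lie within distance $4\Lambda+O(\log\Lambda)$ of $y$. Moreover $\beta$ visits at least $q-2$ distinct vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Existence is Lemma \ref{lem:hole}. Let $K$ be a stage before $A$, with interior $U$. At least $\delta_0n/3$ triangles lie outside $K$. By Proposition \ref{prop:growth}, $V(r_1)\ge\vv/2$ for $r_1=\log g+2\log\Lambda+C$.

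Suppose that $R(K)>r_1+J$ for an integer $J\ge1$. By \eqref{eq:inside}, some $r\in[r_1,r_1+J-1]$ has $V(r+1)-V(r)\le Cn/J$. Let $u=\min(1,(r+1-d_U(x,\cdot))_+)$, extended by $0$ outside $U$. By conformal invariance of the energy and by \eqref{eq:inside},
$$\mathcal E(u)\le Cn/J,\qquad\mu(u=1)\ge cV(r_1)\ge cn,\qquad\mu(u=0)\ge c\delta_0n .$$
If $J$ is a large constant this contradicts Lemma \ref{lem:energy}. Hence $R(K)\le r_1+C$, and \eqref{eq:reach} concludes.

(ii) Let $r_2=\Lambda+2\log\Lambda+C_M$, with $C_M$ large in terms of $M$. Call a stage $K$ of the exploration from $y$ \emph{early} if all previous stages have $R\le r_2$. The peeled triangles of an early stage lie within distance $5\Lambda$ of $y$, by \eqref{eq:reach}. By \eqref{eq:tangle}, the fundamental group of their union has cyclic image in $\pi_1(X)$.

Add to $K$ the complementary component containing $x$, if it is a disc. The resulting set has no complementary disc, so its regular neighbourhood is $\pi_1$-injective, and is therefore a disc or an annulus. Thus an early stage is not $X$, has $\chi(K)\ge-1$ and has at most three holes. Moreover some component $\Sigma$ of $X\setminus K$ has genus at least $(g-1)/3$, and hence at least $cn$ triangles.

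Let $K$ be the last early stage, so that $R(K)>r_2$. By \eqref{eq:inside} and Proposition \ref{prop:growth},
$$|K|\ge ce^{C_M}\log n.$$
Suppose that all its holes are shorter than $q$. By Lemma \ref{lem:large}, $\Sigma$ has more than $2n-\eps_0n$ triangles. So $X\setminus\Sigma$ is a piece containing $K$, and Lemma \ref{lem:piece}(a) gives $|K|\le C(3q+\log n)$. This is a contradiction for large $C_M$. Therefore $B$ exists and is early, and \eqref{eq:reach} gives the distance bound.

Finally, gluing the triangles of $B$ along their common edges gives a connected surface with $|\partial B|$ boundary vertices and Euler characteristic at most $1$. We obtain $B$ by identifying some of these vertices. Since $\chi(B)\ge-1$, there are at most two identifications. So $\beta$ visits at least $q-2$ distinct vertices.
\end{proof}

\subsection{Collision by splicing}
Call $(T,x,y)$, with its two marked sides, \emph{bad} if $T$ satisfies the degree bound of Lemma \ref{lem:deg}, the stages $A$ and $B$ exist, $\beta$ visits at least $q-2$ distinct vertices, and $A\cap B=\varnothing$.

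\begin{proposition}\label{prop:splice}
If $M$ is large enough, then whp there are no $x,y$ such that $(T,x,y)$ is bad.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the set of bad triples in which $T$ is rooted at the marked side of the triangle of $x$. The probability to be bounded is at most $6n|\mathcal B|/\tau(n,g)$.

Fix a triple in $\mathcal B$. Let $p\ge\delta_0n$ and $q'\in[q,2q]$ be the lengths of $\alpha$ and $\beta$, and put $S=S(A\cup B)$. No component of $S$ is a disc. Indeed, such a component would be a component of $X\setminus A$ missing $y$, or of $X\setminus B$ missing $x$, and it would have been filled.

\emph{Step 1: splices.} Let $\varphi$ send each edge of a hole to the next edge of that hole. We name a corner by the edge entering it. To \emph{splice} a corner $a$ of $\alpha$ with a corner $b$ of $\beta$ is to exchange the values $\varphi(a)$ and $\varphi(b)$.

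Fix corners $b_0$ and $b_1=\varphi(b_0)$ of $\beta$ at distinct vertices. Fix also corners $a_1$ and $a_0=\varphi^{q'-1}(a_1)$ of $\alpha$ at distinct vertices. These exist, for otherwise some vertex would carry at least $p/q'$ corners, against the degree bound.

Let $j$ be an odd integer in $[\log n,\log n+2]$. Choose $b_2,\dots,b_j$ so that $b_1,\dots,b_j$ appear in this cyclic order on $\beta$ and $b_0,\dots,b_j$ lie at distinct vertices. There are at least $\binom{q-4}{j-1}$ choices. Choose a sequence $a_2,\dots,a_j$ of corners of $\alpha$ outside the arc from $a_1$ to $a_0$, so that $a_0,\dots,a_j$ lie at distinct vertices. By the degree bound there are at least $(p/2)^{j-1}$ choices.

Splice $a_i$ with $b_i$ for $1\le i\le j$. Let $\pi$ be the $j$-cycle describing the order of $a_1,\dots,a_j$ along $\alpha$. Starting from $a_i$, the new permutation follows $\beta$ up to $b_{i+1}$, and then $\alpha$ up to $a_{\pi(i+1)}$, with indices taken modulo $j$ in $\{1,\dots,j\}$. Its cycles on $\alpha\cup\beta$ thus correspond to those of $\pi\circ(1\,2\cdots j)$.

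The family of sequences $(a_2,\dots,a_j)$ is invariant under permutations, so $\pi$ is uniformly distributed among $j$-cycles. For odd $j$, the product of a uniform $j$-cycle with a fixed one is a $j$-cycle with probability $2/(j+1)$ \cite{Boc80,Sta11}. We keep only the choices producing a single cycle. Their number is at least
\begin{equation}\label{eq:many}
\frac2{j+1}\binom{q-4}{j-1}\Big(\frac p2\Big)^{j-1}\ge\Big(\frac{\delta_0Mn}5\Big)^{j-1}.
\end{equation}
On this single cycle, $a_0$ comes exactly $q'$ steps after $b_0$. Splicing $a_0$ with $b_0$ therefore splits it into two cycles, of lengths $p$ and $q'$.

\emph{Step 2: the new surface.} Detach $S$ from $\alpha$ and $\beta$. Glue its two freed boundary cycles to the two new cycles of the same lengths, starting at positions given by a fixed rule. Keep all other gluings. Call the result $T'$, and its surface $X'$.

Each splice merges a vertex of $A$ with a vertex of $B$, and the $2(j+1)$ vertices involved are distinct. So $T'$ is connected and has $j+1$ fewer vertices than $T$. Its genus is $g+(j+1)/2$. Both $A$ and $B$ sit in $T'$ as the same rooted maps as before. They share $j+1$ vertices and no edge, and the complement of their union is still the interior of $S$.

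\emph{Step 3: the explorations are unchanged.} We claim that the exploration of $T'$ from $x$ aimed at $y$ has the same stages as in $T$, up to $A$. The chosen edge depends only on the current stage, and the triangle across it lies in $A$. By induction it is enough to check that filling acts in the same way. Let $K'\subset A$ be the set about to be filled.

A component filled in $T$ consists of triangles of $A$ with no side on a hole of $A$. The surgery does not affect it, so it is also filled in $T'$.

Conversely, let $D$ be a disc component of $X'\setminus K'$. If $D$ contained a triangle of $S$, it would contain a whole component of $X'\setminus(A\cup B)$. As $A\cup B$ is connected in $X'$, this component would be a disc by $(*)$, which is impossible. Hence $D$ contains no triangle of $S$, and no triangle sharing an edge with $S$. Since $B$ is edge-connected, shares edges with $S$ and shares none with $A$, the disc $D$ contains no triangle of $B$ either. So $D$ consists of triangles of $A$ with no side on a hole of $A$. It is then a disc component of $X\setminus K'$ missing $y$, and is filled in $T$.

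This proves the claim. The same argument applies to $B$.

\emph{Step 4: counting.} By Step 3, the triple $(T',x,y)$ determines $A$ and $B$. Their common vertices reveal the splices. To recover $T$ it remains to glue two boundary cycles of $S$ back to $\alpha$ and $\beta$, which can be done in at most $(6n)^2$ ways. There are at most $6n$ choices for the marked side at $y$. So \eqref{eq:many} and \eqref{eq:ratio} give
$$|\mathcal B|\Big(\frac{\delta_0Mn}5\Big)^{j-1}\le(6n)^3\,\tau\Big(n,g+\frac{j+1}2\Big)\le(6n)^3(Cn)^{j+1}\tau(n,g).$$
The probability of a bad triple is therefore at most $Cn^6(C/(\delta_0M))^{j-1}$. Since $j\ge\log n$, this tends to $0$ for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
Work on the intersection of the high-probability events used above. Let $x,y$ be centres of triangles with $d(x,y)\ge\log g$. By Lemma \ref{lem:two} and Proposition \ref{prop:splice}, the sets $A$ and $B$ exist and intersect.

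Let $P_A$ and $P_B$ be the unions of their peeled triangles, and suppose that these are disjoint. Then $P_B$ lies in the component of $X\setminus P_A$ containing $y$, which is disjoint from $A$. So the connected set $A$ lies in the component of $X\setminus P_B$ containing $x$, which is disjoint from $B$. This is a contradiction.

Hence $P_A$ meets $P_B$, and Lemma \ref{lem:two} gives $d(x,y)\le\log g+7\Lambda+O(\log\Lambda)$. Every point of $X$ is within distance $\Lambda+C$ of a centre by Lemma \ref{lem:schwarz}. Therefore
$$\diam(X)\le\log g+9\Lambda+O(\log\Lambda)\le\log g+10\log\log g$$
for large $n$. The lower bound was explained in the introduction.
\end{proof}

\section{Comments}\label{sec:comments}

\subsection{The spectral gap}
By Theorem \ref{thm:iso} and Cheeger's inequality, an open set of area $a\le\vv/2$ has first Dirichlet eigenvalue at least $\frac14-C/\log^2(\vv/a)$. An eigenfunction of $X$ with eigenvalue bounded away from $1/4$ from below must therefore be spread over a positive fraction of the surface. Our arguments do not exclude such eigenfunctions.

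\begin{conjecture}
For every $\theta\in(0,1/2)$ we have $\lambda_1(X)\to1/4$ in probability.
\end{conjecture}

\subsection{Perspectives}
We did not optimize the constant $10$. Eight of the nine terms $\Lambda$ in the proof pay for possible passages near vertices of logarithmic degree. By analogy with random regular graphs \cite{BF82}, we expect the diameter to be $\log g+\log\log g$ up to a tight error.

The two endpoints of the range of $\theta$ are not covered. Suppose that $T$ has about $n^s$ vertices, with $0<s<1$. A typical vertex should then be the centre of an embedded disc of radius about $(1-s)\log n$. This suggests a diameter asymptotic to $\max(1,2-2s)\log n$, which would interpolate between Theorem \ref{thm:diam} and \cite{BCP21a}. When $1\ll g\ll n$ we still expect $(1+o(1))\log g$. There the gap $\lambda(\theta)<\lambda(0)$ behind Lemma \ref{lem:piece} closes, and a different argument is needed.

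\end{document}
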